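\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bz}{\mathbf z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title[Twists by characters of composite conductor]{Twists of $GL(3)$ $L$-functions by characters of composite conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any Hecke-Maass cusp form for $SL(3,\Z)$, and let $\chi$ be a primitive character of conductor $M=QR$, with $Q$ squarefree and prime to $R$. We prove that
$$L(\tfrac12,\pi\otimes\chi)\ll M^{\eps}\bigl(M^{2/3}R^{-1/3}+M^{1/2}R^{1/2}\bigr).$$
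For smooth squarefree $M$ this gives the exponent $3/5$, which was known only for self-dual $\pi$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a fixed Hecke-Maass cusp form for $SL(3,\Z)$ and $\chi$ a primitive character modulo $M$. The convexity bound for $L(\frac12,\pi\otimes\chi)$ is $M^{3/4+\eps}$. For prime $M$, Munshi \cite{Mu}, following his conditional result in \cite{Mu4}, obtained the exponent $3/4-1/308$. The saving was raised to $1/36$ by Holowinsky and Nelson \cite{HN} and to $1/32$ by Sharma \cite{Sh}. Composite moduli were treated in \cite{Mu2}, and Lin and Michel \cite{LM} save $3/40$ when $M$ has a prime factor of size $M^{2/5}$.

For self-dual $\pi$ one can use the nonnegativity of central values, and much more is known. Extending work of Blomer \cite{Bl}, Ganguly, Humphries, Lin and Nunes \cite{GHLN} obtain the exponent $5/8$ for all $M$, and $3/5$ when $M$ is a product of coprime factors of sizes $M^{4/5}$ and $M^{1/5}$. Here we remove the primality assumption from the theorem of \cite{Mu}, and reach $3/5=3/4-3/20$ with no hypothesis on $\pi$.

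\begin{thm}\label{mthm}
Let $\pi$ be a Hecke-Maass cusp form for $SL(3,\Z)$, and let $\chi$ be a primitive character modulo $M=QR$, where $Q$ is squarefree and $(Q,R)=1$. Then
\begin{equation}\label{main}
L(\tfrac12,\pi\otimes\chi)\ll_{\pi,\eps} M^{\eps}\bigl(M^{2/3}R^{-1/3}+M^{1/2}R^{1/2}\bigr).
\end{equation}
In particular the bound is $M^{3/5+\eps}$ if $R\asymp M^{1/5}$. If $M$ is squarefree with no prime factor larger than $M^\eta$, where $0<\eta\le1/3$, then
\begin{equation}\label{smooth}
L(\tfrac12,\pi\otimes\chi)\ll_{\pi,\eps} M^{3/5+\eta/5+\eps}.
\end{equation}
\end{thm}

The exponent is below $5/8$ when $R=M^\rho$ with $1/8<\rho<1/4$. The choice $R=1$ gives $2/3$ for all squarefree $M$, so the theorem contains the bounds for prime $M$ quoted above. The gain beyond $2/3$ needs a factorization, and we do not obtain $3/5$ for prime $M$.

We use no delta symbol, and estimate a period of the cusp form directly. Let $G=SL(3,\mathbb R)$ and $\Gamma=SL(3,\Z)$, and write $\phi$ for the form as a function on $\Gamma\backslash G$. A matrix of positive determinant is viewed in $G$ after scaling. We write $\|g\|$ for the larger of the operator norms of $g$ and $g^{-1}$. Put
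$$
\bn(x_1,x_2,x_3)=\begin{pmatrix}1&x_1&x_3\\&1&x_2\\&&1\end{pmatrix},\quad \bz(x)=\bn(0,0,x),\quad \ba(y_1,y_2)=\begin{pmatrix}y_1y_2&&\\&y_2&\\&&1\end{pmatrix}.
$$
Let $M^\eps\le L\le M$, and let $\mathcal L$ be the set of primes $\ell\in[L,2L]$ not dividing $M$. For $\ell\in\mathcal L$ define
$$
T_\ell(N,g)=\sideset{}{^\star}\sum_{a\bmod M\ell}\;\sideset{}{^\star}\sum_{b\bmod M}\chi(\bar ab)\int_0^1\phi\Bigl(\bn\Bigl(\frac a{M\ell},\frac bM,x\Bigr)\ba\Bigl(\frac1{N\ell},\frac1N\Bigr)g\Bigr)\,dx .
$$
We need this for
\begin{equation}\label{range}
M\le N\le M^{3/2+2\eps},\qquad \|g\|\le M^{5\eps}.
\end{equation}
The theorem rests on two estimates, in which $\lle$ hides a factor $M^{O(\eps)}$.

\begin{proposition}\label{prop1}
We have $|L(\frac12,\pi\otimes\chi)|^4\lle\mathcal M$, where
$$
\mathcal M=M^2+\frac1L\,\sup_{N,g}\,\frac{N^2}{M^2}\sum_{\ell\in\mathcal L}|T_\ell(N,g)|^2
$$
and the supremum is over the range \eqref{range}.
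\end{proposition}

\begin{proposition}\label{prop2}
In the range \eqref{range} we have
$$
\frac{N^2}{M^2}\sum_{\ell\in\mathcal L}|T_\ell(N,g)|^2\lle Q^3+Q^2R^4L^3 .
$$
\end{proposition}

Since $M^2\le Q^2R^4$, together they give
$$
|L(\tfrac12,\pi\otimes\chi)|^4\lle \frac{Q^3}{L}+Q^2R^4L^2 .
$$
With $L=M^\eps(1+Q/R^4)^{1/3}$ the right side is $\lle Q^{8/3}R^{4/3}+Q^2R^4$, and this is \eqref{main}. For \eqref{smooth}, take for $R$ a divisor of $M$ in $[M^{1/5-3\eta/5},M^{1/5+2\eta/5}]$.

Several ideas come from earlier work. The square of the $L$-value is treated as a $GL(3)\times GL(2)$ object, as in \cite{Bl} and \cite{Sh}, here through Bump's double Dirichlet series \cite{Bu}. The primes $\ell$ form an amplifier in the sense of Duke, Friedlander and Iwaniec, as in \cite{Sh}. Working at a level which is only a divisor of $M$ parallels the conductor lowering of \cite{Mu2} and \cite{LM}. Bounding a period by positivity on the larger group, with a local operator bound off the diagonal, is the method of Marshall \cite{Ma} and Nelson \cite{N}; see also \cite{HuN} and \cite{Y}. Our main inputs are a sharp local bound of this kind (Lemma~\ref{angle}) and the large sieve inequality that follows from it (Lemma~\ref{sieve}).

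\medskip
\textbf{Notation:} We fix a small $\eps>0$ and take $M$ large. We write $A\lle B$ if $A\ll_{\pi,\eps}M^{C\eps}B$ for an absolute constant $C$. The standard row vectors are $e_i$ and the standard column vectors are $e_i'$. A character evaluated at a quotient of products is zero unless every factor is a unit. Finite sets carry the counting measure. The Fourier coefficients $\lambda(m,n)$ are normalized as in \cite{G}.

\section{Outline of the proof}

This section is only a guide and is not used later. Take $N=M^{3/2}$. The integral over $x$ in $T_\ell$ leaves a double Fourier series in the $\lambda(m,n)$, and the sums over $a,b$ twist it by $\bar\chi(m)\chi(n)$. So $N^2T_\ell/M$ is roughly
$$
\lambda(1,\ell)\,\Bigl|\sum_{n\sim N}\lambda(1,n)\chi(n)\Bigr|^2 .
$$

The two factors of $M$ are treated differently. At $Q$ we collect translates of $\phi$ into a vector $F_x$, $x\in\Gamma\backslash G$, indexed by the roughly $Q^3$ flags modulo $Q$. The period only sees the projection of $F_x$ to a subspace of dimension $Q$, which is attached to a point $w$ and a line $w'$ of the projective plane. At $R$ and $\ell$ we stay at level one. Then the domain of the period covers $\Gamma\backslash G$ about $J=R^4L^3$ times, and the sheets over $x$ are indexed by short integer vectors $w,w'$ with $ww'=R^2\ell$. After Cauchy's inequality we have
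$$
|L(\tfrac12,\pi\otimes\chi)|^4\lle \frac{Q^3}{L}\,\Bigl\|\sum_{(w,w')}\Pi(w,w')\Bigr\| ,
$$
where the $\Pi(w,w')$ are the $J$ projections.

The product of two of these projections in general position has norm about $1/Q$, as for random subspaces of the same dimension. This is where Deligne's theorem is used. So the norm of the sum is about $1+J/Q$ at most. With $L=1$ and $R^4=Q$ it is bounded, and we get $Q^{3/4}=M^{3/5}$. For random subspaces the norm of the sum would be about $1+J/Q^2$. Such a bound would give the exponent $1/2$ for $R=M^{1/3}$ and $7/12$ for prime $M$, but we cannot prove it.

\section{From the $L$-value to the period}

By \cite[Chapter 6]{G} there is a smooth function $W\neq0$ on $(0,\infty)^2$ such that
\begin{multline}\label{fourier}
\int_0^1\phi(\bn(x_1,x_2,x_3)\ba(y_1,y_2))\,dx_3\\
=\sum_{m,n\ne0}\frac{\lambda(|m|,|n|)}{|mn|}W(|n|y_1,|m|y_2)e(nx_1+mx_2).
\end{multline}
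Fix $\alpha_1,\alpha_2>0$ and $\alpha>1$ such that $W(\alpha_1y_1,\alpha_2y_2)\ne0$ on $[1,\alpha]^2$. Let
\begin{equation}\label{weight}
V(y)=y^{-it}V_0(y),\qquad |t|\le M^\eps,\quad \operatorname{supp}V_0\subset[1,\alpha],\quad V_0^{(j)}\ll_j1 .
\end{equation}
With $\mathfrak c_\ell(n)$ the Ramanujan sum, put
$$
B_\ell(N)=\frac{\bar\chi(\ell)}{\ell}\sum_{m,n\ge1}\lambda(m,n)\bar\chi(m)\chi(n)\mathfrak c_\ell(n)\,\overline V\Bigl(\frac mN\Bigr)V\Bigl(\frac n{N\ell}\Bigr).
$$

\begin{lem}\label{B}
For $0<N\le M^{3/2+2\eps}$ we have $\sum_{\ell\in\mathcal L}|B_\ell(N)|^2\lle LN^2\mathcal M$.
\end{lem}

\begin{proof}
The Hecke relations and the Rankin-Selberg bound give
$$\sum_{m\le X}\sum_{n\le Y}|\lambda(m,n)|^2\ll(XY)^{1+\eps}.$$
By Cauchy's inequality the sum in the lemma is therefore $\lle LN^4$. This suffices if $N<M$.

Let $N\ge M$. Put $U(y_1,y_2)=y_1y_2V(y_1)\overline V(y_2)/W(\alpha_1y_1,\alpha_2y_2)$, extended by zero to $\mathbb R^2$. We insert \eqref{fourier} in $T_\ell$. The sums over $a$ and $b$ give $\chi(-1)\bar\chi(\ell)M\bar\chi(m)\chi(n)\mathfrak c_\ell(n)$, so by Fourier inversion
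$$
B_\ell(N)=\chi(-1)\frac{N^2}{M}\iint\widehat U(x_1,x_2)\,T_\ell\bigl(N,\bn(x_1,x_2,0)\ba(\alpha_1,\alpha_2)\bigr)\,dx_1dx_2 .
$$
We have $\|\widehat U\|_1\lle1$. As $\phi$ is bounded, the region $|x_1|+|x_2|>M^{2\eps}$ is negligible. Minkowski's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop1}]
Write $L(s)=L(s,\pi\otimes\chi)$ and $A=1+1/\eps$. Choose $t$ maximizing $|L(\frac12+it)|(1+|t|)^{-A}$. If $|t|>M^\eps$, the convexity bound shows that the maximum is $O(1)$, and we are done. Otherwise put $\mathfrak B=|L(\frac12+it)|$. Then
\begin{equation}\label{max}
|L(\tfrac12)|\le\mathfrak B,\qquad |L(\tfrac12+it+iu)|\le\mathfrak B(1+|u|)^A\quad(u\in\mathbb R).
\end{equation}
By the approximate functional equation \cite[Section 5.2]{IK} and a partition of unity, there are $N\le M^{3/2+2\eps}$ and $V$ as in \eqref{weight} with
\begin{equation}\label{afe}
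\mathfrak B\ll1+\frac{|S|\log M}{\sqrt N},\qquad S=\sum_n\lambda(1,n)\chi(n)V\Bigl(\frac nN\Bigr).
\end{equation}

Put $Z=\chi(\ell)\ell^{-s_2}$. From $\lambda(m,1)\lambda(1,n)=\sum_{d|(m,n)}\lambda(m/d,n/d)$ and multiplicativity we get
$$
\sum_{(d,M)=1}\sum_{m,n\geq1}\frac{\lambda(m,n)\bar\chi(m)\chi(n)\mathfrak c_\ell(n)}{\ell\,(dm)^{s_1}(dn)^{s_2}}=\overline{L(\bar s_1)}L(s_2)\,\varrho_\ell,
$$
where
$$
\varrho_\ell=1-\frac1\ell-\frac{1-\lambda(1,\ell)Z+\lambda(\ell,1)Z^2-Z^3}{1-\ell^{-s_1-s_2}} .
$$
On $\Re s_1=\Re s_2=\frac12$ we have $\varrho_\ell/Z=\lambda(1,\ell)+O((1+|\lambda(1,\ell)|)\ell^{-1/2})$. Mellin inversion on these lines and \eqref{max} give
\begin{equation}\label{amp}
\sum_{(d,M)=1}B_\ell(N/d)=\lambda(1,\ell)|S|^2+O\bigl((1+|\lambda(1,\ell)|)L^{-1/2}N\mathfrak B^2\bigr).
\end{equation}
Only $d\le\alpha N$ contribute on the left.

We have $\sum_{\ell\le X}|\lambda(1,\ell)|^2\log\ell\sim X$ by \cite{LWY}, since Hypothesis H holds for $GL(3)$ \cite{RS}. Only $O(1)$ primes in $[L,2L]$ divide $M$, and $|\lambda(1,\ell)|\le3\ell^{5/14}$ by \cite{KS}. Hence $\sum_{\ell\in\mathcal L}|\lambda(1,\ell)|^2\asymp|\mathcal L|\asymp L/\log L$. We take the Euclidean norm of \eqref{amp} over $\ell$, and use Lemma~\ref{B} and \eqref{afe}. This gives
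$$
\mathfrak B^2\ll M^{O(\eps)}\mathcal M^{1/2}+L^{-1/2}(\log M)^2\,\mathfrak B^2 .
$$
Since $L\ge M^\eps$, the last term can be absorbed on the left.
\end{proof}

\section{Flags and frames}

Let $q|M$ with $(q,M/q)=1$. When working modulo $q$ we write $\chi$ for the $q$-part of our character. A \emph{flag} modulo $q$ is a pair $(P,l)$ of a unimodular row and a unimodular column over $\Z/q\Z$, each taken up to units, with $Pl=0$. The group $GL(3,\Z/q\Z)$ acts on the set $\mathcal X_q$ of flags by $(P,l)g=(Pg,g^{-1}l)$. Put $\ff(g)=(e_1,e_3')g$.

A \emph{frame} is a pair $(w,w')$ of a row and a column such that $ww'$ is a unit. For each point $v$ of the projective line $vw'=0$ we define a function on $\mathcal X_q$ by
$$
\xi_v(P,l)=\chi\left(\frac{\det(P,w,v)\,(wl)}{(Pw')\,(vl)}\right).
$$
Let $\mathcal V(w,w')$ be the span of these functions, and $\Pi(w,w')$ the orthogonal projection onto it. Both depend only on $w$ and $w'$ up to units, and both are tensor products over the prime power factors of $q$. Acting by $g$ on $P,l,w,w',v$ simultaneously multiplies $\xi_v$ by $\chi(\det g)$.

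\begin{lem}\label{gram}
For any coefficients $f(v)$ we have
$$\Bigl\|\sum_vf(v)\xi_v\Bigr\|^2\le2^{\omega(q)}q^3\sum_v|f(v)|^2 .$$
If $q=p$ is prime, then $\|\xi_v\|^2=p(p-1)^2$, and $\langle\xi_v,\xi_{\tilde v}\rangle=-(p-1)^2$ for $v\ne\tilde v$.
\end{lem}

\begin{proof}
We may assume that $q=p^j$ and $(w,w')=(e_2,e_2')$. On the support of the $\xi_v$ we normalize $P_2=l_2=1$. These flags correspond bijectively to the matrices
$k=\left(\begin{smallmatrix}-P_3&l_1\\P_1&l_3\end{smallmatrix}\right)\in SL(2,\Z/q\Z)$, and
\begin{equation}\label{sl2}
\xi_v=\vartheta((v_1,v_3)k),\qquad \vartheta(x,y)=\chi(x/y).
\end{equation}
So $\|\xi_v\|^2=q\varphi(q)^2$.

Scaling a column of $k$ does not change $\xi_v\bar\xi_{\tilde v}$, so the inner product can be computed by averaging over $GL(2,\Z/q\Z)$. This group is transitive on pairs of points of $\PP^1$ at a given $p$-adic distance. Since $\chi$ is primitive, $\vartheta$ sums to zero on each class of $\PP^1$ modulo $p^{j-1}$. Such a class has $n$ elements, where $n=p+1$ if $j=1$ and $n=p$ otherwise. Hence for $v\ne\tilde v$ the inner product is $-\|\xi_v\|^2/(n-1)$ if $v,\tilde v$ lie in the same class, and is zero otherwise. The absolute row sums of the Gram matrix are therefore at most $2q^3$.
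\end{proof}

The next lemma is proved in Section~\ref{sec-char}.

\begin{lem}\label{angle}
Let $q=p$ be prime. Let $(w_1,w_1')$ and $(w_2,w_2')$ be projectively distinct frames, with projections $\Pi_1$ and $\Pi_2$. Then, with an absolute implied constant,
$$
\|\Pi_1\Pi_2\|\ll\begin{cases}p^{-1/2}&\text{if }w_1w_2'=w_2w_1'=0,\\ p^{-1}&\text{otherwise.}\end{cases}
$$
\end{lem}

We now attach to $\phi$ a function on $\mathcal X_Q$. Let $\Gamma^-\subset\Gamma$ consist of the matrices which are lower triangular modulo $Q$. Then $\ff$ identifies $\Gamma^-\backslash\Gamma$ with $\mathcal X_Q$. Put
$$
\psi(g)=\frac1Q\sum_{c\bmod Q}\phi\bigl(\ba(Q,Q)^{-1}\bz(cQ)g\bigr).
$$
The function $\phi(\ba(Q,Q)^{-1}g)$ is invariant under the subgroup of $\Gamma^-$ given by $Q^2|\gamma_{13}$, and the $\bz(cQ)$ represent the cosets of this subgroup. So $\psi$ is left $\Gamma^-$-invariant. We define $F_g:\mathcal X_Q\to\mathbb C$ by $F_g(\ff(\gamma))=\overline{\psi(\gamma g)}$. For $\gamma\in\Gamma$ we then have
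\begin{equation}\label{equiv}
\|\Pi(w,w')F_{\gamma g}\|=\|\Pi(w\gamma,\gamma^{-1}w')F_g\| .
\end{equation}

\begin{lem}\label{norm}
We have $\int_{\Gamma\backslash G}\|F_g\|^2dg\lle Q^2$.
\end{lem}

\begin{proof}
Normalize inner products on congruence quotients by the volume, so that they are invariant under rational translations. Then
$$\langle\psi,\psi\rangle=\frac1Q\sum_{c\bmod Q}\langle\phi(\bz(c/Q)\,\cdot\,),\phi\rangle.$$
If $c/Q$ has denominator $d$, then $\bz(c/Q)\in\Gamma\operatorname{diag}(d,1,1/d)\Gamma$. So the summand is $\langle\phi,\phi\rangle$ times the eigenvalue of this double coset divided by its degree. That ratio is
$$
\prod_{p|d}\frac{p^2|\lambda(1,p)|^2-(p^2+p+1)}{(p^2+p)(p^2+p+1)} .
$$
Each factor is at most $9/p$ in absolute value, because $|\lambda(1,p)|\le3\sqrt p$. Hence $\langle\psi,\psi\rangle\ll10^{\omega(Q)}/Q$. It remains to multiply by $[\Gamma:\Gamma^-]\lle Q^3$.
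\end{proof}

\section{A large sieve for frames}

Put
$$
X=RL^{1/3}M^{6\eps},\qquad X'=RL^{2/3}M^{6\eps},\qquad J=R^4L^3 .
$$
In this section we fix $x\in G$ and $1\le Y\le M^2$ such that
\begin{equation}\label{short}
|yx|\ge\frac1{X'\sqrt Y},\qquad |x^{-1}y'|\ge\frac1{X\sqrt Y}
\end{equation}
for all nonzero integer rows $y$ and columns $y'$. Let $\mathcal S_x$ be the set of pairs of primitive integer vectors $(w,w')$ with
$$
|wx|\le X,\qquad |x^{-1}w'|\le X',\qquad ww'=R^2\ell\ \text{ for some }\ell\in\mathcal L .
$$
These are frames modulo $Q$. For $a,b|Q$ let $\mathcal N(a,b)$ be the largest number of elements of $\mathcal S_x$ with $w$ in a given class of $\PP^2(\Z/a\Z)$ and $w'$ in a given class of $\PP^2(\Z/b\Z)$.

We will use a standard fact. If a lattice of rank $r$ has $r$ independent vectors of length at most $T$, then it has $\asymp T^r/\mathrm{covol}$ vectors of length at most $T$. In particular a lattice of rank two has $O(1+T^2/\mathrm{covol})$ primitive vectors of length at most $T$.

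\begin{lem}\label{count}
If $a,b|Q$ and $\max(a/b,b/a)\le XX'$, then $\mathcal N(a,b)\lle(JY+Q)/\sqrt{ab}$.
\end{lem}

\begin{proof}
Replacing $x$ by $\gamma x$, we may assume that its rows are a reduced basis, with lengths $\mu_1,\mu_2,\mu_3$. Then $|w_k|\ll A_k=X/\mu_k$ and $|w_k'|\ll B_k=X'\mu_k$. By \eqref{short},
$$
Y^{-1/2}\ll A_k,B_k\ll XX'Y^{1/2}.
$$
Since $B_1B_2B_3\asymp X'^3$, the number of integer columns with $|x^{-1}y'|\le X'$ is
\begin{equation}\label{single}
\ll\prod_k(1+B_k)\ll X'^3Y\lle\frac{JY}{RL}.
\end{equation}
The same bound holds for the rows with $|yx|\le X$, as $X\le X'$.

Next we count all integer pairs with $|yx|\lle X$ and $|x^{-1}y'|\lle X'$ such that $yy'$ is a nonzero multiple of $R^2$. There are $\lle L$ values of $yy'$. Some product $y_ky_k'$ is nonzero. Each of the other two pairs of coordinates has $\lle R^2LY^{1/2}$ values, and then the divisor bound leaves $\lle1$ values of $(y_k,y_k')$. So there are $\lle JY$ such pairs.

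Let $w'$ occur in $\mathcal S_x$, with partner $w_0$ say. Let $\nu(w')$ be the number of integer rows $y$ with $|yx|\le X$ and $R^2|yw'$. Adding $(1+\lfloor XX'/R^2L\rfloor)w_0$ to such a row makes $yw'$ positive. So the last count gives
\begin{equation}\label{pairs}
\sum_{w'}\nu(w')\lle JY .
\end{equation}

Now let $\Lambda\subset\Z^3$ have index prime to $a$, and suppose that it has $\nu$ points in an ellipsoid centred at $0$. We claim that $O(1+\nu/a)$ of these are primitive and lie in a given class of $\PP^2(\Z/a\Z)$. This is clear if such points span at most a line. Otherwise they span a space $E$ of dimension at least two. For each $p|a$ their reductions modulo $p$ span a line, while the reduction of $\Lambda\cap E$ has dimension $\dim E$. So they generate a sublattice of index at least $a$ in $\Lambda\cap E$, and the standard fact proves the claim.

We apply the claim to $w$ for fixed $w'$, and then to $w'$ with $b$ in place of $a$. With \eqref{single} and \eqref{pairs} we get
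$$
\mathcal N(a,b)\lle1+\frac{JY}{RLb}+\frac{JY}a .
$$
This proves the lemma for $a\ge b$, because $a/b\le XX'\lle(RL)^2$ and $\sqrt{ab}\le Q$. For $a<b$ we exchange the roles of $w$ and $w'$.
\end{proof}

\begin{lem}\label{sieve}
For every $F:\mathcal X_Q\to\mathbb C$ we have
$$
\sum_{(w,w')\in\mathcal S_x}\|\Pi(w,w')F\|^2\lle\Bigl(1+\frac{JY}Q\Bigr)\|F\|^2 .
$$
\end{lem}

\begin{proof}
Index the frames by $i$. The norm of $\sum_i\Pi_i$ equals that of the block matrix $(\Pi_i\Pi_j)$, so it is at most the norm of the matrix $(\|\Pi_i\Pi_j\|)$. For $cd|Q$ put $\mathcal A_{c,d}(i,j)=1$ if the frames $i,j$ are projectively equal modulo $c$ and $w_iw_j'\equiv w_jw_i'\equiv0\bmod d$. Put $\mathcal A_{c,d}(i,j)=0$ otherwise. By Lemma~\ref{angle},
$$
\|\Pi_i\Pi_j\|\lle\frac1Q\sum_{cd|Q}c\sqrt d\;\mathcal A_{c,d}(i,j).
$$
It is therefore enough to show that the symmetric matrix $\mathcal A=\mathcal A_{c,d}$ satisfies
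\begin{equation}\label{adj}
\|\mathcal A\|\lle\frac{JY+Q}{c\sqrt d}.
\end{equation}

Suppose first that $d>XX'$. Then $\mathcal A(i,j)=1$ forces $w_iw_j'=w_jw_i'=0$, and hence $c=1$. The lattice $\{yx:y\in\Z^3,\ yw_i'=0\}$ has covolume $|x^{-1}w_i'|\ge R^2L/X$. So for given $i$ there are $\ll1+X^3/R^2L\lle R$ choices of $w_j$. In the same way there are $\lle RL$ choices of $w_j'$. Thus $\|\mathcal A\|\lle R^2L\le\sqrt J\le(J+Q)/\sqrt Q$, which gives \eqref{adj}.

Now let $d\le XX'$. We bound the row sums of $\mathcal A^2$. Fix $i$, and let $j$ have a common neighbour with $i$. Let $d_1$ be the product of the primes $p|d$ modulo which $w_j$ is proportional to $w_i$, and define $d_2$ in the same way with $w_j'$ and $w_i'$. For given $d_1,d_2$ there are at most $\mathcal N(cd_1,cd_2)$ such $j$. If $k$ is a common neighbour, then $w_k$ is annihilated by $w_i'$ and $w_j'$ modulo $d$, so its class modulo $cd/d_2$ is determined. Likewise the class of $w_k'$ modulo $cd/d_1$ is determined. By Lemma~\ref{count},
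$$
\|\mathcal A\|^2\le\sum_{d_1,d_2|d}\mathcal N(cd_1,cd_2)\,\mathcal N\Bigl(\frac{cd}{d_2},\frac{cd}{d_1}\Bigr)\lle\frac{(JY+Q)^2}{c^2d}. \qedhere
$$
\end{proof}

\section{Cauchy and folding}

We now prove Proposition~\ref{prop2}. Fix $N$ and $g_0$ in the range \eqref{range}, and write $T_\ell=T_\ell(N,g_0)$. Put
$$
H=N/M,\qquad h=\ba(1/H,1/H),\qquad \tau=\ba(R\ell,R),\qquad K=QR^2\ell ,
$$
so that $1\le H^2\lle M$. We use the groups
$$
\Gamma_\ell^\flat=\Gamma\cap\tau\Gamma\tau^{-1},\qquad
\Gamma_\ell=\Gamma\cap\tau\Gamma^-\tau^{-1}=\{\gamma\in\Gamma:\ M\ell|\gamma_{12},\ M|\gamma_{23},\ K|\gamma_{13}\}.
$$
Let $\Delta\cong SL(2,\Z)$ be the subgroup of $\Gamma$ fixing $e_2$ and $e_2'$. With $\xi_v$ attached to the frame $(e_2,e_2')$ modulo $M$, define a function on $\Gamma_\ell\backslash\Gamma$ by
$$
\Theta(\gamma)=\xi_{e_3}(\ff(\gamma))\,\mathbf 1_{\ell\nmid\gamma_{11}\gamma_{12}} .
$$

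Let $a,b,c$ run over residue systems modulo $M\ell$, $M$, $K$. The matrices $\bn(a,b,c)$ represent, once each, the cosets $\Gamma_\ell\gamma$ for which $\gamma_{11}$ is prime to $M\ell$ and the upper left $2\times2$ minor is prime to $M$. (Use the LU decomposition at each prime dividing $M$, and the first row at $\ell$.) Off these cosets $\Theta$ vanishes, and $\Theta(\bn(a,b,c))=\chi(-b/a)\mathbf 1_{\ell\nmid a}$. Moreover
$$
\bn\Bigl(\frac a{M\ell},\frac bM,\frac x{M^2\ell}\Bigr)\ba\Bigl(\frac1{N\ell},\frac1N\Bigr)=\ba(Q,Q)^{-1}\tau^{-1}\bn(a,b,x)h .
$$
Averaging over $x$ modulo $M^2\ell=QK$, we find
$$
T_\ell(N,g)=\frac{\chi(-1)}K\int_0^1\sum_{\gamma\in\Gamma_\ell\backslash\Gamma}\Theta(\gamma)\,\psi(\tau^{-1}\gamma\bz(x)hg)\,dx .
$$

There is a fixed $k\in C_c^\infty(G)$ with $\phi(g)=\int\phi(gg')k(g')dg'$. So $T_\ell=\int T_\ell(N,g)\Phi(g)dg$ with $\Phi(g)=k(g_0^{-1}g)$. On the support $\Omega$ of $\Phi$ we have $\|g\|\ll M^{5\eps}$. Put
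$$
\Psi(g)=\int_{\mathbb R}\Phi(h^{-1}\bz(x)g)\,dx,\qquad E(\gamma,g)=\sum_{\eta\in\bz(\Z)\backslash\Delta}\Theta(\gamma\eta^{-1})\Psi(\eta g).
$$
The function $\Psi$ is supported on $\bz(\mathbb R)h\Omega$. Since $h^{-1}\bz(x)=\bz(H^2x)h^{-1}$, we have $\Psi\lle H^{-2}$.

Let $Y(g)=\min_{\eta\in\Delta}\|\eta g\|^2$. Let $\mathcal D$ be a fundamental domain for $\Delta$ on $\Delta\bz(\mathbb R)h\Omega$, chosen so that $Y(g)=\|g\|^2$ on $\mathcal D$. Then
\begin{equation}\label{folded}
T_\ell=\frac{\chi(-1)}K\int_{\mathcal D}\sum_{\gamma\in\Gamma_\ell\backslash\Gamma}E(\gamma,g)\,\psi(\tau^{-1}\gamma g)\,dg ,
\end{equation}
and
\begin{equation}\label{sizes}
|e_2g|,\ |g^{-1}e_2'|\ll M^{5\eps}\qquad(g\in\mathcal D).
\end{equation}
Let $y(x)$ be the largest imaginary part in the $SL(2,\Z)$-orbit of $x+i/H^2$. On $\bz(x)h\Omega$ we have $Y(g)\lle y(x)\le H^2$. Also
\begin{equation}\label{height}
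\int_0^1y(x)\,dx\le1+\sum_{1\le c\le H}\sum_{d\in\Z}\int_0^1\frac{H^{-2}\,dx}{(cx+d)^2+c^2H^{-4}}\ll\log2H .
\end{equation}

Write $\gamma=\gamma_1\beta$ in \eqref{folded}, where $\gamma_1\in\Gamma_\ell\backslash\Gamma_\ell^\flat$ and $\beta$ runs over representatives of $\Gamma_\ell^\flat\backslash\Gamma$. As $\Gamma^\flat_\ell$ has level prime to $Q$, we may take $\beta\equiv1\bmod Q$, and $\gamma_1\mapsto\ff=\ff(\tau^{-1}\gamma_1\tau)$ is a bijection onto $\mathcal X_Q$. We have $\psi(\tau^{-1}\gamma g)=\overline{F_{\tau^{-1}\beta g}(\ff)}$.

The part of $\Theta(\gamma_1\beta\eta^{-1})$ modulo $R\ell$ does not depend on $\gamma_1$, and its part modulo $Q$ is a constant multiple of $\xi_{e_3\eta\tau}(\ff)$. So $E(\gamma_1\beta,g)$, as a function of $\ff$, lies in $\mathcal V(e_2,e_2')$. It vanishes unless
\begin{equation}\label{beta}
\beta\in\Gamma_\ell^\flat\,\bn(a,b,c)\,\Delta\quad\text{for some integers $a,b,c$ with }(a,R\ell)=(b,R)=1 .
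\end{equation}
Cauchy's inequality now gives $|T_\ell|^2\le K^{-2}\,\mathfrak V_\ell\,\mathfrak U_\ell$, where
$$
\mathfrak V_\ell=\int_{\mathcal D}Y(g)\sum_{\gamma\in\Gamma_\ell\backslash\Gamma}|E(\gamma,g)|^2dg,\qquad
\mathfrak U_\ell=\sum_{\beta}\int_{\mathcal D}\frac{\|\Pi(e_2,e_2')F_{\tau^{-1}\beta g}\|^2}{Y(g)}\,dg ,
$$
and $\beta$ is restricted by \eqref{beta}.

\begin{lem}\label{V}
We have $\mathfrak V_\ell\lle R\ell^2M^3/H^2$.
\end{lem}

\begin{proof}
The map $\Gamma_\ell\backslash\Gamma\to\mathcal X_M\times\PP^2(\F_\ell)$, $\gamma\mapsto(\ff(\gamma),e_1\gamma)$, has fibres of size $R$. Once the second coordinate is fixed, $\Theta(\gamma\eta^{-1})$ equals $\xi_{e_3\eta}(\ff(\gamma))$ times a factor $0$ or $1$ depending only on $\eta$. So Lemma~\ref{gram} gives
$$
\sum_\gamma|E(\gamma,g)|^2\lle R\ell^2M^3\sum_{v\in\PP^1(\Z/M\Z)}\Bigl(\sum_{e_3\eta\equiv v}|\Psi(\eta g)|\Bigr)^2 .
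$$
In the inner sum the $e_3\eta$ are distinct primitive vectors in a sublattice of index $M$ in $\Z e_1+\Z e_3$. The image of this sublattice under $g$ has covolume $M|g^{-1}e_2'|\ge M/|e_2g|\gg M^{1-5\eps}$. If $\Psi(\eta g)\ne0$ then $|e_3\eta g|\lle H$. So the inner sum has $\lle1+H^2/M\lle1$ nonzero terms. We apply Cauchy's inequality to it, unfold, and use $\Psi\lle H^{-2}$ for one factor $\Psi$. This gives
$$
\mathfrak V_\ell\lle\frac{R\ell^2M^3}{H^2}\int_0^1\int_GY(\bz(x)hg)\,|\Phi(g)|\,dg\,dx .
$$
The lemma follows from \eqref{height}.
\end{proof}

\begin{lem}\label{U}
We have $\sum_{\ell\in\mathcal L}\mathfrak U_\ell\lle Q^2+QJ$.
\end{lem}

\begin{proof}
Write $\tau^{-1}\beta g=\gamma x$, with $\gamma\in\Gamma$ and $x$ in a fundamental domain for $\Gamma$. The integer matrix $\delta=\beta^{-1}\tau\gamma$ has determinant $R^3\ell$ and determines $\ell$, $\beta$ and $\gamma$. We have $g=(R^3\ell)^{-1/3}\delta x$. Put
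$$
w=e_2\delta,\qquad w'=R^2\ell\,\delta^{-1}e_2' .
$$
Since $\beta\equiv1\bmod Q$, \eqref{equiv} shows that the integrand in $\mathfrak U_\ell$ is $\|\Pi(w,w')F_x\|^2/Y(g)$.

By \eqref{beta} we can write $\delta=\eta\,\bn(a,b,c)^{-1}\tau\gamma_0$ with $\eta\in\Delta$ and $\gamma_0\in\Gamma$. Then
$$
w=(0,R,-b)\gamma_0,\qquad w'=\gamma_0^{-1}(a,R\ell,0)^{\mathsf T}.
$$
So $w$ and $w'$ are primitive, and $ww'=R^2\ell$. By \eqref{sizes} we have $(w,w')\in\mathcal S_x$. The row lattice of $\delta$ is
$$
(R^2\ell\Z\times R\Z\times\Z)\gamma_0=\{y\in\Z w+R\Z^3:\ R^2\ell\,|\,yw'\},
$$
which depends only on $(w,w')$. Hence two matrices $\delta$ with the same $(w,w')$ differ on the left by an element of $\Delta$. Since $g\in\mathcal D$, each $(w,w')$ arises at most once for given $x$.

The matrices $\delta$ and $R^2\ell\delta^{-1}$ are integral, so \eqref{short} holds with $Y=Y(g)$ for each $g$ lying over $x$. Take the smallest of these values of $Y$. By Lemma~\ref{sieve}, the total integrand at $x$ is
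$$\lle Y^{-1}(1+JY/Q)\|F_x\|^2\le(1+J/Q)\|F_x\|^2.$$
We integrate over $x$ and use Lemma~\ref{norm}.
\end{proof}

Since $R\ell^2M^3/K^2=Q$, Lemmas~\ref{V} and \ref{U} give $H^2\sum_\ell|T_\ell|^2\lle Q^3+Q^2J$. This is Proposition~\ref{prop2}.

\section{The character sums}\label{sec-char}

It remains to prove Lemma~\ref{angle}. Here $\chi$ is a nontrivial character of $\F_p^\times$, and we may assume that $p$ is large. We call the case $w_1w_2'=w_2w_1'=0$ \emph{exceptional}. Up to transposition, the substitution $(P,l,w,w',v)\mapsto(l,P,w',w,w\times v)$ turns $\xi_v$ into a constant multiple of $\bar\xi_v$. So we may assume that $w_1$ and $w_2$ are not proportional.

\subsection{Reduction to a complete sum}
Choose coordinates in which $w_1,w_2$ span the plane $\F_p^2\times\{0\}$, and write $[\cdot,\cdot]$ for the determinant on this plane. Define $u_i\in\F_p^2$ by $(s,0)w_i'=[u_i,s]$. From now on, equalities among $u_i,w_i,\theta,y$ are meant in $\PP^1$. Thus $w_1\ne w_2$ and $u_i\ne w_i$, and the exceptional case is $u_1=w_2$, $u_2=w_1$. The points of the line $w_i'$ are $(u_i,0)$ and $(o_i+ru_i,1)$, $r\in\F_p$, for some $o_i\in\F_p^2$. If $u_1\ne u_2$ we take $o_1=o_2$. If $u_1=u_2$ we scale $w_2'$ so that the two vectors agree.

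By Lemma~\ref{gram}, each element of $\mathcal V(w_i,w_i')$ has the form
$$
\Xi_i=c_i\,\xi_{u_i}+\sum_{r\in\F_p}f_i(r)\,\xi_{o_i+ru_i},\qquad\sum_rf_i(r)=0,
$$
and $\|\Xi_i\|^2\asymp p^3(|c_i|^2+\|f_i\|^2)$. We normalize $|c_i|^2+\|f_i\|^2=1$. We must show that $\langle\Xi_1,\Xi_2\rangle$ is $O(p^2)$, or $O(p^{5/2})$ in the exceptional case. We drop the index $i$ when only one frame is involved.

Consider first the flags with $P_3=0$. In the model \eqref{sl2} they correspond to the $k$ for which $uk$ has first coordinate zero. There $\xi_u=0$, and $\xi_{o+ru}=\bar\chi(a+rb)$ up to a factor of modulus one independent of $r$, where $(a,b)$ runs over $\F_p\times\F_p^\times$. By Parseval in $a$, the sum of $|\Xi|^2$ over these flags is at most $p^2$. So they contribute $O(p^2)$.

Each remaining flag is given by a point $(P,1)$ with $P\in\F_p^2$, and by the direction $y\in\PP^1$ of its line. In these coordinates
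$$
\xi_v=\chi\left(\frac{[w,P-v][y,w]}{[u,P-v][y,P-v]}\right)\quad(v=o+ru),\qquad
\xi_u=\chi\left(\frac{[w,u][y,w]}{[u,P-o][y,u]}\right).
$$
Put $\widehat\Xi(\theta,y)=\sum_P\Xi(P,y)e([\theta,P]/p)$ for $\theta\in\F_p^2$. The remaining flags contribute
\begin{equation}\label{planch}
p^{-2}\sum_{\theta,y}\widehat\Xi_1(\theta,y)\overline{\widehat\Xi_2(\theta,y)} .
\end{equation}
Let $\mathfrak g$ be the Gauss sum of $\bar\chi$, let $\hat f(a)=\sum_rf(r)e(ar/p)$, and put
$$
\mathcal G(\theta,y)=\chi([y,w])\sum_{s\in\PP^1}\chi\left(\frac{[w,s][\theta,s]}{[u,s][y,s]}\right).
$$
Summing first along lines through the origin, and using $\hat f(0)=0$, we find
\begin{equation}\label{ft}
\widehat\Xi(\theta,y)=\mathfrak g\,e\Bigl(\frac{[\theta,o]}p\Bigr)\times
\begin{cases}\hat f([\theta,u])\,\mathcal G(\theta,y)&\text{if }[\theta,u]\ne0,\\[2pt]
c\,p\,\chi\bigl(a[w,u][y,w]/[y,u]\bigr)&\text{if }\theta\text{ is the vector }au.\end{cases}
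\end{equation}
By Weil's bound $\mathcal G\ll\sqrt p$, except possibly at $(\theta,y)=(w,u)$, where $\mathcal G\ll p$.

A change of the variable $s$ gives, for $\theta,y\notin\{u,w\}$,
\begin{equation}\label{hyp}
\mathcal G(\theta,y)=\chi\left(\frac{[y,w][w,\theta]}{[u,y]}\right)\mathcal F(z),\qquad z=\frac{[u,\theta][w,y]}{[w,\theta][u,y]},
\end{equation}
where
$$\mathcal F(z)=\sum_{s\ne0}\bar\chi(s-1)\chi(1-z/s).$$
For $z\ne0,1$ this is, up to sign, the trace function of a hypergeometric sheaf, which we also call $\mathcal F$. By \cite[Theorem 8.4.2]{K1} it is lisse of rank two on $\PP^1-\{0,1,\infty\}$, tame, pure of weight one and geometrically irreducible. Its monodromy at $0$ is a nontrivial unipotent, and the characters of its monodromy at $\infty$ are $\chi$ and $\bar\chi$. Its geometric monodromy group is irreducible and has a nontrivial unipotent, so it contains $SL(2)$. Hence $\mathcal F$ stays geometrically irreducible under pullback by any nonconstant map of curves.

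We now bound the part of \eqref{planch} where $\theta$ has direction $u_1$. The direction $u_2$ is symmetric. If $u_1=u_2$, the sum over $y$ is $\sum_{y\ne u_1}\chi([y,w_1]/[y,w_2])\ll1$, and this part is $O(p^2)$. If $u_1\ne u_2$, then since $\sum|\hat f_2|\le p$, this part is at most $p|\Sigma|$, where
$$
\Sigma=\sum_y\chi\left(\frac{[y,w_1]}{[y,u_1]}\right)\overline{\mathcal G_2(u_1,y)} .
$$
We always have $\Sigma\ll p^{3/2}$, which is enough in the exceptional case. If $u_1\ne w_2$, then \eqref{hyp}, the irreducibility of $\mathcal F$ and Deligne's theorem \cite{D} give $\Sigma\ll p$. Finally let $u_1=w_2$ and $u_2\ne w_1$. For $y\ne u_2$, $\mathcal G_2(w_2,y)$ is then $\chi^2([y,w_2]/[y,u_2])$ times a constant $O(\sqrt p)$, coming from a Jacobi sum. The resulting rational function of $y$ has a simple zero at $w_1$, so $\Sigma\ll p$ by Weil's bound.

For the other directions put
$$
\kappa(\theta)=\sum_{y\in\PP^1}\mathcal G_1(\theta,y)\overline{\mathcal G_2(\theta,y)} .
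$$
This is a function on $\PP^1$, and $\kappa\ll p^2$. By \eqref{ft}, the rest of \eqref{planch} is
$$
\frac1p\sum_{\theta\neq 0}e\Bigl(\frac{[\theta,o_1-o_2]}p\Bigr)\hat f_1([\theta,u_1])\overline{\hat f_2([\theta,u_2])}\,\kappa(\theta).
$$
If $u_1\ne u_2$, this form in $\hat f_1,\hat f_2$ is a convolution on $\F_p^\times$. If $u_1=u_2$, it is diagonal. Since $\|\hat f_i\|^2\le p$, it is in both cases bounded by the largest of the sums
$$
|\mathfrak C|,\qquad\mathfrak C=\sum_{\theta\in\PP^1-\{u_1,u_2\}}\varpi(\theta)\kappa(\theta).
$$
Here $\varpi$ is a multiplicative character of $[\theta,u_1]/[\theta,u_2]$ if $u_1\ne u_2$, and an additive character of an affine coordinate on $\PP^1-\{u_1\}$ if $u_1=u_2$. So Lemma~\ref{angle} follows from the next lemma.

\subsection{Square-root cancellation}

\begin{lem}
We have $\mathfrak C\ll p^{5/2}$ in the exceptional case, and $\mathfrak C\ll p^2$ otherwise.
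\end{lem}

\begin{proof}
Suppose that $\varpi$ is trivial. We restore $\theta=u_1,u_2$ at a cost of $O(p^2)$, open both $\mathcal G_i$, and sum over $\theta$ first. This forces the two variables $s$ to be equal, with a factor $p$. The sum over $y$ is then $\sum_{y\ne s}\chi([y,w_1]/[y,w_2])\ll1$. So $\mathfrak C\ll p^2$.

Let $\varpi$ be nontrivial. Put $\mathcal B=\{u_1,u_2,w_1,w_2\}$, and let $\mathcal U\subset\PP^1\times\PP^1$ be the surface where $\theta,y\notin\mathcal B$ and $\theta\ne y$. The terms outside $\mathcal U$ contribute $O(p^2)$. By \eqref{hyp}, the summand on $\mathcal U$ is the trace function of $\mathcal K=\mathcal L_\varpi\otimes\mathcal K_0$, where
$$
\mathcal K_0=\mathcal L_{\chi(\rho)}\otimes z_1^*\mathcal F\otimes z_2^*\overline{\mathcal F},\qquad
\rho=\frac{[y,w_1][w_1,\theta][u_2,y]}{[y,w_2][w_2,\theta][u_1,y]} .
$$
Here $\mathcal L_\varpi$ and $\mathcal L_{\chi(\rho)}$ are the usual sheaves of rank one, and $\overline{\mathcal F}$ is defined with $\bar\chi$ in place of $\chi$. The sheaf $\mathcal K$ is lisse and pure of weight two. Up to a shift, its cohomology with compact support is that of a character sum in four variables of bounded degree. So its Betti numbers are bounded absolutely \cite[Theorem 12]{K2}. By Deligne's theorem, $\mathfrak C\ll p^{5/2}$ if $H^4_c(\mathcal U,\mathcal K)=0$, and $\mathfrak C\ll p^2$ if in addition $H^3_c(\mathcal U,\mathcal K)=0$. (Cohomology is taken over $\overline{\F}_p$.)

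\emph{Restriction to curves.} Let $C$ be a smooth irreducible curve which crosses the line $y=w_1$ transversally at a point with $\theta\notin\mathcal B$. We claim that
\begin{equation}\label{curve}
H^2_c(C\cap\mathcal U,\mathcal K)=0 .
\end{equation}
At the crossing point $z_1$ has a simple zero, so $z_1^*\mathcal F$ has unipotent monodromy. If $w_1\ne u_2$, then $\rho$ has a simple zero there and $z_2^*\overline{\mathcal F}$ is unramified. So inertia has no coinvariants, and \eqref{curve} holds. If $w_1=u_2$, then $\rho$ has a double zero and $z_2$ has a simple pole. Both pullbacks are irreducible on $C$. So \eqref{curve} could fail only if $\mathcal L_\varpi\otimes\mathcal L_{\chi(\rho)}\otimes z_1^*\mathcal F$ were geometrically dual to $z_2^*\overline{\mathcal F}$. This would force the local characters $\{\chi^2,\chi^2\}$ and $\{\chi,\bar\chi\}$ to agree, which is impossible.

Applied to the fibres of the projection $\theta$, \eqref{curve} gives $R^2\theta_!\mathcal K=0$. So $H_c^4(\mathcal U,\mathcal K)=0$, and the exceptional case is done. It remains to show that $H^3_c(\mathcal U,\mathcal K)=0$ in the other cases.

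\emph{The case $u_1=u_2$.} We have
$$H^3_c(\mathcal U,\mathcal K)=H^2_c(\PP^1-\mathcal B,\ \mathcal L_\varpi\otimes R^1\theta_!\mathcal K_0),$$
and $\mathcal L_\varpi$ is wildly ramified at $u_1$. So it is enough that $R^1\theta_!\mathcal K_0$ is tame. For this we use $\ell_0$-adic coefficients, with a prime $\ell_0\equiv1\bmod(p-1)$ which is a primitive root modulo $p$. Then $R^1\theta_!\mathcal K_0$ is defined over $\mathbb Q_{\ell_0}$ and has bounded rank $n$. For $p>n+1$ the group $GL(n,\mathbb Q_{\ell_0})$ has no element of order $p$, so wild inertia acts trivially.

\emph{The case $u_1\ne u_2$.} As we are not in the exceptional case, we may assume by symmetry that $u_1\ne w_2$. Choose the coordinate on $\PP^1$ so that $u_1=0$ and $w_2=\infty$, and consider $\sigma=\theta/y:\mathcal U\to\mathbb G_m$. Its general fibre satisfies \eqref{curve}, so $R^2\sigma_!\mathcal K$ has finite support. Hence $H^3_c(\mathcal U,\mathcal K)$ is a quotient of $H^2_c(\mathbb G_m,R^1\sigma_!\mathcal K)$. It is enough to show that the inertia group $I$ at $0$ has no coinvariants on the generic stalk of $R^1\sigma_!\mathcal K$.

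Let $j:\mathcal U\to\overline{\mathcal U}$ be the inclusion in the blow-up of $\PP^1\times\PP^1$ at $(0,0)$ and $(\infty,\infty)$. Then $\sigma$ extends to a proper map $\overline{\mathcal U}\to\PP^1$. Its fibre over $0$ is $C_1\cup C_2$, the union of the strict transforms of $\theta=u_1$ and $y=w_2$. Near this fibre the boundary has normal crossings and $\mathcal K$ is tame. The monodromy of $\mathcal K$ around $C_1$ is unipotent times the nontrivial character defining $\varpi$. Around $C_2$ it is unipotent times $\bar\chi$.

By Abhyankar's lemma, the stalk of $Rj_*\mathcal K^\vee$ at a point of $C_1\cup C_2$ is the cohomology of the tame local fundamental group. This group is abelian, and it contains an element acting without the eigenvalue $1$. So the stalk vanishes. By proper base change, the cohomology of $I$ with values in the generic stalk of $R\sigma_*\mathcal K^\vee$ vanishes. Since $I$ has cohomological dimension one, it has no invariants on the generic stalk of $R^1\sigma_*\mathcal K^\vee$. Poincar\'e duality on the generic fibre gives the required statement.
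\end{proof}

This proves Lemma~\ref{angle}, and with it Theorem~\ref{mthm}.

\end{document}
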